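\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\FF}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rad}{rad}

\title{An effective Siegel theorem for all curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We make Siegel's theorem on integral points effective for curves of arbitrary genus. On any affine curve of positive genus, or with at least three points at infinity, the logarithmic height of an $S$-integral point over a number field $K$ is at most $(2\Delta_KN_S)^C$. Here $\Delta_K$ is the absolute discriminant, $N_S$ is the product of the norms of the primes in $S$, and $C$ is computable from the curve. In particular, there is an algorithm that decides whether a polynomial equation in two variables has a solution in integers. The proof does not use linear forms in logarithms.
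\end{abstract}

\section{Introduction}

Let $K$ be a number field of degree $d$ and absolute discriminant $\Delta_K$. For a place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\Q$, and put $\mu_v=[K_v:\Q_v]/d$. The letter $S$ denotes a finite set of places of $K$ containing the archimedean ones, and $N_S$ is the product of the norms $\Nm v$ of its finite places. For $\alpha\in K$ put
\[
h(\alpha)=\sum_v\mu_v\log^+|\alpha|_v,\qquad
h^S(\alpha)=\sum_{v\notin S}\mu_v\log^+|\alpha|_v,
\]
where $\log^+=\max(0,\log)$. Thus $\alpha$ is an $S$-integer exactly when $h^S(\alpha)=0$.

Let $X$ be a curve and $\varphi$ a nonconstant rational function on it. Suppose that $X$ has positive genus or that $\varphi$ has at least three poles. Siegel's theorem \cite{Si}, extended to $S$-integers by Mahler and Lang \cite{La}, says that $\varphi(P)$ is an $S$-integer for only finitely many $P\in X(K)$. Its proof gives no bound for the heights of these points. We prove such a bound.

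\begin{theorem}\label{main}
Let $X$ be a smooth projective geometrically connected curve of genus $g$ over a number field $k$, and let $\varphi\in k(X)$ be nonconstant. Assume that $g\ge1$, or that $\varphi$ has at least three distinct poles in $X(\Qb)$. There is an effectively computable constant $C=C(k,X,\varphi)$ with the following property. For every finite extension $K/k$, every $S$, and every $P\in X(K)$ that is not a pole of $\varphi$,
\[
h(\varphi(P))\le(2\Delta_KN_S)^C\,\bigl(1+h^S(\varphi(P))\bigr).
\]
In particular, if $\varphi(P)$ is an $S$-integer, then $h(\varphi(P))\le(2\Delta_KN_S)^C$.
\end{theorem}

The elements of $K$ of bounded height can be listed, and so can the fibres of $\varphi$. Hence the finite set in Siegel's theorem can always be determined. This settles Hilbert's tenth problem for two integer unknowns.

\begin{corollary}\label{H10}
There is an algorithm which, given $f\in\Z[x,y]$, decides whether $f(x,y)=0$ has a solution in $\Z^2$. It also decides whether the set of solutions is finite, and lists the solutions if it is.
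\end{corollary}

Theorem~\ref{main} also constrains points that are not integral. Take $k=K=\Q$ and write $\varphi(P)=a/b$ in lowest terms, with $b>0$. Choosing $S=\{\infty\}$, and then $S=\{\infty\}\cup\{p:p\mid b\}$, gives
\[
|a|\le(2b)^{C'},\qquad \log\max(|a|,b)\le(2\rad b)^{C'}
\]
with a computable $C'$. The first inequality extends Feldman's effective improvement of Liouville's theorem \cite{Fe} to all these curves.

We do not make the dependence of $C$ on the curve explicit, and we do not bound the heights of all rational points.

\subsection*{Previous results}

Baker's theory of linear forms in logarithms makes Siegel's theorem effective in genus zero and for Thue, hyperelliptic and superelliptic equations \cite{Ba1,Ba2}. Baker and Coates \cite{BC} treated genus one. Bilu \cite{Bi} gave the general criterion behind these results: the method applies when some \'etale cover of the affine curve carries two units that are multiplicatively independent modulo constants. This includes Galois covers of the affine line and many modular curves. Runge's method, in Bombieri's form \cite{Bo83}, applies when $\#S$ is smaller than the number of Galois orbits of points at infinity.

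Much later work improves the bounds within these classes; a recent example is \cite{Pa1}. For elliptic curves, Bosser and Surroca \cite{BS} used elliptic logarithms to study the dependence on both $K$ and $S$. Their bound involves a Mordell--Weil basis, and they state a bound in terms of $d$, $\Delta_K$ and $N_S$ under the Birch and Swinnerton-Dyer conjecture.

In higher genus there are further results for special families, such as those of Alp\"oge \cite{Al} and of Corvaja, Lombardo and Zannier \cite{CLZ}. Alp\"oge and Lawrence \cite{AL} give an algorithm for rational points whose termination depends on the Hodge, Tate and Fontaine--Mazur conjectures. To our knowledge, no unconditional method was available even for a general curve of genus two with one point removed. Theorem~\ref{main} has no hypothesis beyond Siegel's.

\subsection*{The method}

After passing to an \'etale cover, there are three points at infinity $c_0,c_1,c_\infty$. Let $P$ be an integral point of large height $H$. If $c_\infty-c_0$ were the divisor of a function $u$, then $u(P)$ would be essentially an $S$-unit. The box principle would then give an $S$-unit $w$ of bounded height and an integer $n$, of the order of $H$, with two properties:
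\begin{itemize}
\item $w^n$ has nearly the same absolute values as $u(P)$;
\item $w$ is close to $1$ at the places where $P$ is close to $c_1$.
\end{itemize}
In general $u$ does not exist. But $w$ still does, because its construction uses only the distances from $P$ to the three points.

We replace the missing powers $u^{-j}$ by the functions that have a zero of order at least $j$ at $c_0$ and a pole of order at most $j+\Lambda$ at $c_\infty$. The number $\Lambda$ is fixed, so the cost of this replacement is about $\Lambda H$, \emph{independently of $j$}. From these functions we build a polynomial in $x$ that vanishes to high order at $(c_1,1)\in X\times\mathbf G_m$. A resultant shows that it vanishes only to low order at $(P,w)$. The product formula then bounds $H$.

This is an instance of the Thue--Siegel principle \cite{Bo82}, with $w$ as the auxiliary approximation. The use of the box principle to obtain effective results on $\mathbf G_m$ in this way is due to Bombieri \cite{Bo93}; see also \cite{BB}. Our zero estimate is a form of Dyson's lemma \cite{Dy}, close to those of Viola \cite{Vi} and Vojta \cite{Vo}, and we prove it in full. The shape of the auxiliary polynomial was suggested by the thin strip of monomials in Pasten's recent work on the $abc$ conjecture \cite{Pa2}, which builds on work of R.~Zhang.

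\section{Functions and heights}\label{sec:fun}

In Sections~\ref{sec:fun}--\ref{sec:three} we fix a smooth projective geometrically connected curve $X/k$ of genus $g\ge0$ and three distinct points $c_0,c_1,c_\infty\in X(k)$.

Constants implied by $O$ and $\ll$ depend only on these data and on finitely many auxiliary functions and vector fields, chosen below. They never depend on $K$, $S$ or $P$. The auxiliary objects, and the algebraic relations among them, can be computed by effective Riemann--Roch \cite{He} and linear algebra. Every constant is computable from them.

We write $O_v(Z)$ for a quantity bounded by $\kappa_vZ$. Here $\kappa_v\ge0$ is a constant of the same kind, which depends only on the place of $\Q$ below $v$ and is zero for all but finitely many places of $\Q$. Thus $\sum_v\mu_vO_v(Z)=O(Z)$, uniformly in $K$.

Put $m=2g+1$. For $j\in\{0,1,\infty\}$ choose $z_j\in k(X)$ with polar divisor exactly $mc_j$. For $P\in X(K)\setminus\{c_0,c_1,c_\infty\}$ define
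\[
\lambda_{j,v}=\frac1m\log^+|z_j(P)|_v,\qquad
h_j=\sum_v\mu_v\lambda_{j,v},\qquad H=h_\infty .
\]
So $\lambda_{j,v}$ measures how close $P$ is to $c_j$ at $v$. Theorem~\ref{main} will be deduced from the following statement.

\begin{theorem}\label{three}
Put $U=1+\sum_{v\notin S}\mu_v(\lambda_{0,v}+\lambda_{1,v}+\lambda_{\infty,v})$. Then
\[
H\le e^{O(d)}\,\Delta_K^{3}\,N_S^{15}\,U .
\]
\end{theorem}

\subsection*{Functions with one pole}

Let $R\subset k(X)$ be the ring of functions regular outside $c_\infty$. Put $\deg f=-\ord_{c_\infty}f$ and $R_N=\{f\in R:\deg f\le N\}$. Then $\dim R_N\ge N+1-g$.

Write $z=z_\infty$. For each residue class $b$ modulo $m$, choose a nonzero $u_b\in R$ whose degree is as small as possible in that class. The products $z^au_b$, with $a\ge0$, have distinct degrees, and they realize every degree that occurs in $R$. Hence those of degree at most $N$ form a basis of $R_N$, and the $u_b$ form a basis of $R$ over $k[z]$. Let $\|f\|_v$ be the largest $v$-adic absolute value of the coordinates of $f$ in the basis $(z^au_b)$.

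Let $y\in R$ be a fixed element and $D$ a fixed $k$-derivation of $R$. For $N\ge1$ and $f,f'\in R_N$ we have
\begin{align}
\log\|yf\|_v&\le\log\|f\|_v+O_v(1),\label{n1}\\
\log\|ff'\|_v&\le\log\|f\|_v+\log\|f'\|_v+O_v(N),\label{n2}\\
\log\|Df\|_v&\le\log\|f\|_v+O_v(N),\qquad \deg Df\le\deg f+O(1).\label{n3}
\end{align}
These follow by expanding the finitely many elements $yu_b$, $u_bu_{b'}$, $u_bDz$ and $Du_b$ in the basis.

\begin{lemma}\label{value}
Let $N\ge1$, $0\ne f\in R_N$ and $j\in\{0,1\}$. Then for every place $v$,
\[
\log|f(P)|_v\le\log\|f\|_v+(\deg f)\,\lambda_{\infty,v}-(\ord_{c_j}f)\,\lambda_{j,v}+O_v(N).
\]
\end{lemma}

\begin{proof}
The characteristic polynomial of $u_b$ over $k(z)$ has the form $Y^m+a_1(z)Y^{m-1}+\dots+a_m(z)$, with $a_i\in k[z]$. Since $c_\infty$ is the only pole of $z$, the polynomial $a_i$ has degree at most $i\deg(u_b)/m$ in $z$. The usual bound for the roots of a polynomial gives $\log|u_b(P)|_v\le\deg(u_b)\lambda_{\infty,v}+O_v(1)$. Summing over the basis, we obtain
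\begin{equation}\label{weak}
\log|f(P)|_v\le\log\|f\|_v+(\deg f)\lambda_{\infty,v}+O_v(N).
\end{equation}
This proves the lemma if $\lambda_{j,v}=0$.

Let $i=\ord_{c_j}f$, so that $0\le i\le N$. The function $f_1=f^mz_j^{\,i}$ lies in $R$ and has degree at most $m\deg f$. Put $\alpha=z(c_j)$ and $y=(z-\alpha)^mz_j$. Then $y$ is a fixed element of $R$, and
\[
(z-\alpha)^{mi}f_1=f^my^i .
\]
By \eqref{n1} and \eqref{n2}, the logarithm of the norm of the right side is at most $m\log\|f\|_v+O_v(N)$. In the basis $((z-\alpha)^au_b)$, multiplication by $(z-\alpha)^{mi}$ only shifts coordinates. On functions of degree $O(N)$, passing between the two bases changes the logarithm of the norm by $O_v(N)$. Therefore
\[
\log\|f_1\|_v\le m\log\|f\|_v+O_v(N).
\]
If $\lambda_{j,v}>0$, then $\log|f_1(P)|_v=m\log|f(P)|_v+mi\lambda_{j,v}$. Apply \eqref{weak} to $f_1$ and divide by $m$.
\end{proof}

We also need equations for orders of vanishing. For $j\in\{0,1\}$, fix a derivation $D_j$ of $R$ that does not vanish at $c_j$ as a vector field. It exists because $X\setminus\{c_\infty\}$ is affine. Put $\ell_{j,s}(f)=(D_j^sf)(c_j)$. For an integer $i\ge0$,
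\begin{equation}\label{jet1}
\ord_{c_j}f\ge i\iff \ell_{j,s}(f)=0\quad\text{for }0\le s<i.
\end{equation}
Iterating \eqref{n3} and evaluating at $c_j$ gives
\begin{equation}\label{jet2}
\log|\ell_{j,s}(z^au_b)|_v\le O_v(N^2)\qquad(s\le N,\ z^au_b\in R_N).
\end{equation}

\subsection*{Siegel's lemma and comparison of heights}

For a nonzero vector $\mathbf a$ over $k$, put $h(\mathbf a)=\sum_v\mu_v\log\max_i|a_i|_v\ge0$. Let $\sigma(\mathbf a)$ be the number of its nonzero entries. The next lemma is the theorem of Bombieri and Vaaler (\cite{BV}, \cite[\S2.9]{BG}), combined with Hadamard's inequality.

\begin{lemma}\label{siegel}
Consider a system of homogeneous linear equations over $k$ with nonzero coefficient vectors $\mathbf a_1,\dots,\mathbf a_s$. If its solution space has dimension $r$, then that space has a basis $\mathbf x_1,\dots,\mathbf x_r$ with
\[
\sum_{i=1}^rh(\mathbf x_i)\le\sum_{j=1}^s\Bigl(h(\mathbf a_j)+\tfrac12\log\sigma(\mathbf a_j)\Bigr)+\frac{r\log\Delta_k}{2[k:\Q]} .
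\]
\end{lemma}

The following facts are classical. We include proofs to show that the constants are effective.

\begin{lemma}\label{compare}
\textup{(a)} If $i\ne j$, then $\min(\lambda_{i,v},\lambda_{j,v})=O_v(1)$.

\textup{(b)} For $j\in\{0,1\}$ we have $|h_j-H|\ll(1+H)^{2/3}$.
\end{lemma}

\begin{proof}
(a) The image of $(z_i,z_j):X\to\mathbf P^1\times\mathbf P^1$ misses $(\infty,\infty)$. So its equation, of bidegree $(a,b)$ say, contains the monomial $z_i^az_j^b$. Dividing the equation by this monomial bounds $\min(|z_i(P)|_v,|z_j(P)|_v)$ as required.

(b) Let $N\ge1$ and consider the space of $f\in R_{N+2g}$ with $\ord_{c_j}f\ge N$. By \eqref{jet1}, \eqref{jet2} and Lemma~\ref{siegel}, it has a basis whose coordinate vectors have height $O(N^3)$. The divisor $(N+2g)c_\infty-Nc_j$ has degree $2g$, so it has no base point. Hence some basis element satisfies $f(P)\ne0$. Lemma~\ref{value} and the product formula give
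\[
Nh_j\le(N+2g)H+O(N^3).
\]
Taking $N=\lceil(1+H)^{1/3}\rceil$, we get $h_j\le H+O((1+H)^{2/3})$. Exchanging the roles of $c_j$ and $c_\infty$ gives $H\le h_j+O((1+h_j)^{2/3})$. The two inequalities prove (b).
\end{proof}

\section{A zero estimate}

Let $\FF=\Qb(X)$. For $Q\in X(\Qb)$, $a\in\Qb$ and a real number $\theta$, define
\[
\nu_{Q,a,\theta}\Bigl(\sum_j\phi_j(x-a)^j\Bigr)=\min_j\,(\ord_Q\phi_j+j\theta)
\]
on $\FF[x]$. For each $Q$, fix an extension of $\ord_Q$ to an algebraic closure $\overline\FF$. The same formula then defines $\nu_{Q,a,\theta}$ on $\overline\FF[x]$. By Gauss's lemma it is additive on products.

Let $L,n,\Lambda$ be positive integers. We say that $F=\sum_{i=0}^Lf_ix^i\in\FF[x]$ has \emph{type} $(L,n,\Lambda)$ if every $f_i$ is regular outside $c_\infty$ and
\begin{equation}\label{type}
\ord_{c_0}f_i\ge\frac in,\qquad \ord_{c_\infty}f_i\ge-\frac in-\Lambda .
\end{equation}

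\begin{lemma}\label{zero}
Let $F\ne0$ have type $(L,n,\Lambda)$, and let $q\ge\max(n\Lambda,L/n)$ be an integer. Let $Q_1,Q_2$ be distinct points of $X(\Qb)\setminus\{c_0,c_\infty\}$, and let $a_1,a_2\in\Qb^\times$. Put $I_r=\nu_{Q_r,a_r,1/q}(F)$. Then
\[
\sum_{r=1}^2\max(0,\,I_r-\Lambda-1)^2\le\frac{2L\Lambda}{q}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: additive invariants.}
Put $\theta_{c_0}=-1/n$, $\theta_{c_\infty}=1/n$, and $\theta_Q=0$ for all other $Q$. Write $\nu_Q=\nu_{Q,0,\theta_Q}$. For nonzero $G\in\FF[x]$ define
\[
\omega(G)=-\sum_Q\nu_Q(G)\in\tfrac1n\Z,\qquad
\varepsilon_r(G)=\nu_{Q_r,a_r,1/q}(G)-\nu_{Q_r}(G).
\]
These are additive on products, and they vanish on $\FF^\times$ and on $x$. The definition of $\varepsilon_r$ also makes sense over $\overline\FF$.

If the coefficient $\phi_j$ of $x^j$ in $G$ is nonzero, then
\begin{equation}\label{coef}
\ord_Q\phi_j+j\theta_Q\ge\nu_Q(G)\ \text{ for all }Q,\qquad
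\sum_Q(\ord_Q\phi_j+j\theta_Q)=0.
\end{equation}
Hence $\omega(G)\ge0$. For $\alpha\in\overline\FF$ and $s=\ord_{Q_r}(\alpha-a_r)$ we have
\begin{equation}\label{linear}
\nu_{Q_r}(x-\alpha)=\min(0,s),\qquad
\varepsilon_r(x-\alpha)=\min(1/q,s)-\min(0,s).
\end{equation}
Factoring $G$ into linear factors shows that $\varepsilon_r(G)\ge0$.

By hypothesis, $\nu_{c_\infty}(F)\ge-\Lambda$, and $\nu_Q(F)\ge0$ for $Q\ne c_\infty$. Thus
\[
0\le\omega(F)\le\Lambda-\nu_{Q_r}(F)\le\Lambda .
\]
From now on let $G$ be $F$ divided by the largest power of $x$ that divides it. Let $l\le L$ be the degree of $G$. Then
\begin{equation}\label{G}
G(0)\ne0,\qquad \omega(G)\le\Lambda,\qquad \varepsilon_r(G)\ge I_r-\Lambda .
\end{equation}

\emph{Step 2: every root of $G$ has multiplicity at most $q$.}
Let $\Phi\in\FF[x]$ be an irreducible factor of $G$, with exponent $k_\Phi$. Its roots are simple, since the characteristic is zero.

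If $\omega(\Phi)>0$, then $k_\Phi/n\le\omega(G)\le\Lambda$, so $k_\Phi\le n\Lambda\le q$.

If $\omega(\Phi)=0$, then all the inequalities \eqref{coef} for $\Phi$ are equalities. Apply this at $c_0$ to the constant and leading coefficients of $\Phi$, which are both nonzero. It follows that $n$ divides $\deg_x\Phi$. So $k_\Phi\le L/n\le q$.

\emph{Step 3: a second polynomial.}
For a polynomial $p$ over $\Qb$ of degree at most $q$, put $G^*=p(x\partial_x)G$. The operator $p(x\partial_x)$ multiplies the coefficient of $x^i$ by $p(i)$. These operators are exactly the $\Qb$-linear combinations of $x^j\partial_x^j$ with $0\le j\le q$.

Let $\alpha$ be a root of $G$. Since $\alpha\ne0$, Step 2 shows that the condition $G^*(\alpha)=0$ defines a proper linear subspace of the space of all $p$. So does each condition $p(i)=0$ with $0\le i\le l$. Choose $p$ outside these finitely many subspaces. Then $G^*$ is coprime to $G$, has degree $l$, and satisfies $\nu_Q(G^*)=\nu_Q(G)$ for all $Q$.

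Each application of $x\partial_x$ lowers $\nu_{Q_r,a_r,1/q}$ by at most $1/q$. Therefore
\begin{equation}\label{Gstar}
\varepsilon_r(G^*)\ge\varepsilon_r(G)-1 .
\end{equation}

\emph{Step 4: the resultant.}
Let $G_1,G_2\in\overline\FF[x]$ be nonzero, of degrees $l_1,l_2$. We claim that
\begin{equation}\label{res}
\ord_Q\Res(G_1,G_2)\ge l_2\nu_Q(G_1)+l_1\nu_Q(G_2)-l_1l_2\theta_Q,
\end{equation}
and that for $Q=Q_r$ one may add $q\,\varepsilon_r(G_1)\varepsilon_r(G_2)$ to the right side.

All terms are additive on products, in $G_1$ and in $G_2$ separately. Equality holds if one of the two polynomials is constant. So we may take $G_i=x-\alpha_i$. With $t_i=\ord_Q\alpha_i$, inequality \eqref{res} follows from
\[
\ord_Q(\alpha_1-\alpha_2)\ge\min(t_1,t_2)\ge\min(\theta_Q,t_1)+\min(\theta_Q,t_2)-\theta_Q .
\]
For $Q=Q_r$, put $s_i=\ord_Q(\alpha_i-a_r)$. By \eqref{linear}, the additional term is zero unless $s_1,s_2>0$. In that case the right side of \eqref{res} is zero, and
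\[
\ord_Q(\alpha_1-\alpha_2)\ge\min(s_1,s_2)\ge q\min(1/q,s_1)\min(1/q,s_2).
\]
This proves the claim.

Now $\Res(G,G^*)$ is a nonzero element of $\FF$, so its orders sum to zero. Since $\sum_Q\theta_Q=0$, summing the claim over $Q$ gives
\[
q\sum_{r=1}^2\varepsilon_r(G)\,\varepsilon_r(G^*)\le2l\,\omega(G)\le2L\Lambda .
\]
By \eqref{G} and \eqref{Gstar}, both $\varepsilon_r(G)$ and $\varepsilon_r(G^*)$ are at least $\max(0,I_r-\Lambda-1)$.
\end{proof}

\section{The main inequality}

Fix a nonzero derivation $\partial$ of $R$ that vanishes at $c_0$, for instance $\partial=(z-z(c_0))D_0$. Choose an integer $\rho\ge0$ such that $\deg\partial f\le\deg f+\rho$ for all $f\in R$. We also have
\begin{equation}\label{der}
\ord_{c_0}\partial f\ge\ord_{c_0}f,\qquad \ord_{c_1}\partial f\ge\ord_{c_1}f-1 .
\end{equation}

For an integer $\Lambda\ge g+2$ put
\[
A=\Lambda^2,\qquad
B=\left\lceil\frac{A(A+1)/2+1}{\Lambda-g}\right\rceil,\qquad
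E=\Lambda+1+\sqrt{2B\Lambda-(A-\Lambda-1)^2}.
\]
The radicand is positive because $2B\Lambda>A^2$. As $\Lambda\to\infty$, both $2B\Lambda$ and $(A-\Lambda-1)^2$ are $A^2(1+O(1/\Lambda))$. Hence $E=O(\Lambda^{3/2})$. We can therefore fix $\Lambda$, in terms of $g$ and $\rho$ only, so that
\begin{equation}\label{choice}
\frac{A-E}{2}\ge\Lambda+\rho E+1 .
\end{equation}
From now on $\Lambda,A,B,E$ are constants.

\begin{proposition}\label{gap}
There is a computable constant $C_1\ge1$ with the following property. Let $P\in X(K)\setminus\{c_0,c_1,c_\infty\}$ be a point at which $\partial$ does not vanish. Let $n\ge B$ and $q\ge\Lambda n$ be integers, and let $w\in K^\times$. Let $V$ be a finite set of places at which $\lambda_{1,v}>\max(\lambda_{0,v},\lambda_{\infty,v})$. Put
\[
\delta_v=\log|w|_v-\frac{\lambda_{0,v}-\lambda_{\infty,v}}{n}.
\]
Assume that
\begin{enumerate}
\item[\textup{(i)}] $\sum_{v\in V}\mu_v\lambda_{1,v}\ge H/2$;
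\item[\textup{(ii)}] $|w-1|_v\le\exp(-\lambda_{1,v}/q)$ for all $v\in V$;
\item[\textup{(iii)}] $\sum_v\mu_v|\delta_v|\le3$, the sum being over all places of $K$.
\end{enumerate}
Then
\[
H\le C_1\bigl(q+(q/n)^3\bigr).
\]
\end{proposition}

The essential point is that $C_1$ does not depend on $n$, $q$ or $w$.

\begin{proof}
Put $L=Bq$ and $N=\lceil L/n+\Lambda+\rho E+A\rceil$. Then $L\ll q$ and $N\ll q/n\le q$.

\emph{Step 1: the auxiliary polynomial.}
We look for a nonzero polynomial
\[
F=\sum_{i=0}^Lf_i\,x^i=\sum_{j=0}^L\tilde f_j\,(x-1)^j\in R[x],\qquad
\tilde f_j=\sum_i\binom ijf_i,
\]
of type $(L,n,\Lambda)$ such that
\begin{equation}\label{van}
\ord_{c_1}\tilde f_j\ge A-j/q\qquad\text{for all }j.
\end{equation}
The unknowns are the coordinates of the functions $f_i\in R_{\lfloor i/n\rfloor+\Lambda}$. For each $i$ there are at least $\lfloor i/n\rfloor+\Lambda+1-g$ of them.

By \eqref{jet1}, the condition at $c_0$ in \eqref{type} imposes $\lceil i/n\rceil$ linear equations on $f_i$. Condition \eqref{van} imposes $A-\lfloor j/q\rfloor$ equations for each $j<qA$, hence at most $qA(A+1)/2$ in all. So the solution space has dimension at least
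\[
(L+1)(\Lambda-g)-qA(A+1)/2\ \ge\ q,
\]
by the definition of $B$.

We estimate the right side in Lemma~\ref{siegel} using \eqref{jet2}, discarding any equation that is identically zero.
\begin{itemize}
\item There are $O(qN)$ equations at $c_0$. Each has at most $N+1$ nonzero coefficients and height $O(N^2)$.
\item There are $O(q)$ equations at $c_1$. Each has at most $(L+1)(N+1)$ nonzero coefficients and height $O(q+N^2)$, because $\binom ij\le2^L$.
\end{itemize}
The equations therefore contribute $O(q^2+qN^3)$. Let $F$ be a member of smallest height in the basis given by Lemma~\ref{siegel}, and put $\|F\|_v=\max_i\|f_i\|_v$. The basis has at least $q$ members, so
\begin{equation}\label{hF}
\sum_v\mu_v\log\|F\|_v\ll q+N^3 .
\end{equation}

\emph{Step 2: a nonzero value.}
Apply Lemma~\ref{zero} with $(Q_1,a_1)=(c_1,1)$ and $(Q_2,a_2)=(P,w)$. Its hypotheses hold because $q\ge n\Lambda$ and $L/n=Bq/n\le q$. By \eqref{van} we have $I_1\ge A$. Since $2L\Lambda/q=2B\Lambda$, the lemma gives $I_2\le E$.

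Thus there are integers $s,\tau\ge0$ with
\begin{equation}\label{stau}
s\le L,\qquad \tau+s/q\le E,
\end{equation}
such that the coefficient of $(x-w)^s$ in $F$ has order exactly $\tau$ at $P$. The vector field $\partial$ is regular and nonzero at $P$. So applying $\partial^\tau$ to this coefficient gives a function that does not vanish at $P$. Multiplying its value by $w^s$, we obtain an element $\beta\in K^\times$. The two expansions of $F$ give two formulas for it:
\begin{align}
\beta&=\sum_{i=s}^L\binom is\,w^i\,(\partial^\tau f_i)(P)\label{b1}\\
&=w^s\sum_{j=s}^L\binom js\,(w-1)^{j-s}\,(\partial^\tau\tilde f_j)(P).\label{b2}
\end{align}

\emph{Step 3: local estimates.}
All the functions $\partial^\tau f_i$ and $\partial^\tau\tilde f_j$ lie in $R_N$. Since $\tau\le E$, inequality \eqref{n3} bounds the logarithms of their norms by $\log\|F\|_v+O_v(q)$. The binomial coefficients and the number of terms in \eqref{b1} and \eqref{b2} also contribute $O_v(q)$.

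By \eqref{type} and \eqref{der}, the function $\partial^\tau f_i$ has degree at most $i/n+\Lambda+\rho E$ and order at least $i/n$ at $c_0$. Lemma~\ref{value} gives
\begin{align*}
\log|w^i(\partial^\tau f_i)(P)|_v
&\le\log\|F\|_v+i\log|w|_v+\Bigl(\frac in+\Lambda+\rho E\Bigr)\lambda_{\infty,v}-\frac in\lambda_{0,v}+O_v(q)\\
&=\log\|F\|_v+i\delta_v+(\Lambda+\rho E)\lambda_{\infty,v}+O_v(q).
\end{align*}
So \eqref{b1} shows that, at every place $v$,
\begin{equation}\label{e1}
\log|\beta|_v\le\log\|F\|_v+L|\delta_v|+(\Lambda+\rho E)\lambda_{\infty,v}+O_v(q).
\end{equation}

Now let $v\in V$. Then $\lambda_{\infty,v}=O_v(1)$ by Lemma~\ref{compare}(a), so $N\lambda_{\infty,v}=O_v(q)$. By \eqref{van} and \eqref{der}, the function $\partial^\tau\tilde f_j$ has order at least $A-j/q-\tau$ at $c_1$. For $j\ge s$, Lemma~\ref{value}, hypothesis (ii) and \eqref{stau} give
\begin{align*}
\log|(w-1)^{j-s}(\partial^\tau\tilde f_j)(P)|_v
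&\le\log\|F\|_v-\Bigl(\frac{j-s}q+A-\frac jq-\tau\Bigr)\lambda_{1,v}+O_v(q)\\
&\le\log\|F\|_v-(A-E)\lambda_{1,v}+O_v(q).
\end{align*}
Also $|w-1|_v\le1$, so $\log|w^s|_v\le O_v(q)$. By \eqref{b2},
\begin{equation}\label{e2}
\log|\beta|_v\le\log\|F\|_v-(A-E)\lambda_{1,v}+O_v(q)\qquad(v\in V).
\end{equation}

\emph{Step 4: the product formula.}
Use \eqref{e2} for $v\in V$ and \eqref{e1} for $v\notin V$. Since $\sum_v\mu_v\log|\beta|_v=0$, hypotheses (i) and (iii) and the bound \eqref{hF} give
\[
\frac{A-E}2\,H\le(\Lambda+\rho E)H+3L+O(q+N^3).
\]
By \eqref{choice}, $H\ll q+N^3\ll q+(q/n)^3$.
\end{proof}

\section{Construction of the auxiliary unit}

The next lemma does not involve the curve.

\begin{lemma}\label{unit}
Let $V\subset S$ and $\Gamma\ge0$. For $v\in V$ let $\gamma_v\ge0$, with $\sum_{v\in V}\mu_v\gamma_v\le\Gamma$. Put
\[
T=\bigl\lceil\Delta_KN_S^5\,e^{(2\Gamma+10)d}\bigr\rceil .
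\]
Let $(\xi_v)_{v\in S}$ be real numbers such that $\xi_v=0$ for $v\in V$ and $|\sum_{v\in S}\mu_v\xi_v|\le1/T$. Then there are an integer $t$ with $1\le t\le T$ and an $S$-unit $w\in K^\times$ such that
\[
\sum_{v\in S}\mu_v\bigl|\log|w|_v-t\xi_v\bigr|\le2,\qquad
|w-1|_v\le e^{-\gamma_v}\quad(v\in V).
\]
\end{lemma}

\begin{proof}
Write $d_v=d\mu_v$ for the local degree. At a finite place we have $d_v\log|\alpha|_v=-\ord_v(\alpha)\log\Nm v$. For finite $v\in S$, define a real number $\eta_v$ by $d_v\xi_v=-\eta_v\log\Nm v$. For $j=0,1,\dots,T$ put
\[
\mathfrak a_j=\prod_{v\in S,\ v\nmid\infty}\mathfrak p_v^{\lfloor j\eta_v\rfloor},\qquad
Y_j=\exp\Bigl(j\sum_{v\mid\infty}d_v\xi_v\Bigr).
\]
Since $|j\sum_{v\in S}d_v\xi_v|\le d$, we have
\[
e^{-d}\,Y_j/N_S\le\Nm\mathfrak a_j\le e^d\,Y_j .
\]

Let $r=e\,\Delta_K^{1/(2d)}$. Then $r^dY_j\ge\Delta_K^{1/2}\Nm\mathfrak a_j$. By Minkowski's theorem there is a nonzero $w_j\in\mathfrak a_j$ with $|w_j|_v\le re^{j\xi_v}$ at every archimedean place. Write
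\[
(w_j)=\mathfrak a_j\mathfrak b_j,\qquad |w_j|_v=r\,e^{j\xi_v-s_{j,v}}\quad(v\mid\infty),
\]
where $\mathfrak b_j$ is an integral ideal and $s_{j,v}\ge0$. Taking norms gives
\begin{equation}\label{defect}
\Nm\mathfrak b_j\cdot\exp\Bigl(\sum_{v\mid\infty}d_vs_{j,v}\Bigr)\le Z,\qquad Z=e^{2d}\Delta_K^{1/2}N_S .
\end{equation}

We attach four pieces of data to each $j$.
\begin{enumerate}
\item The ideal $\mathfrak b_j$ and the integers $\lfloor s_{j,v}\rfloor$ for $v\mid\infty$. By \eqref{defect}, the number of possibilities is at most
\[
\sum_{\mathfrak b}\ \sum_{(k_v)}\Bigl(\frac{Z}{\Nm\mathfrak b\cdot e^{\sum k_v}}\Bigr)^2
\le Z^2\Bigl(\frac{\zeta(2)}{1-e^{-2}}\Bigr)^d\le2^dZ^2 .
\]
Here $\mathfrak b$ runs over the nonzero integral ideals and the $k_v$ over the nonnegative integers.

\item For each finite $v\in S$, the interval containing the fractional part of $j\eta_v$, when $[0,1)$ is cut into $(\Nm v)^2$ equal intervals. There are $N_S^2$ possibilities in all.

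\item For each finite $v\in V$, the class of the local unit $w_j\pi_v^{-\ord_vw_j}$ modulo $\mathfrak p_v^{m_v}$. Here $\pi_v$ is a fixed uniformizer and $m_v=\lceil d_v\gamma_v/\log\Nm v\rceil$. There are at most $\Nm v\cdot e^{d_v\gamma_v}$ possibilities for each such $v$.

\item For each archimedean $v\in V$, fix a corresponding embedding in $\mathbf C$. Since $\xi_v=0$, the number $w_je^{\lfloor s_{j,v}\rfloor}/r$ has absolute value in $(e^{-1},1]$. Cut $[-1,1]^2$ into $\lceil8e^{\gamma_v}\rceil^2\le81e^{2\gamma_v}$ equal squares, and record a square containing this number. The squares have diameter less than $e^{-1-\gamma_v}$.
\end{enumerate}
The total number of possibilities is at most
\[
2^dZ^2\cdot N_S^2\cdot N_S\cdot81^d\,e^{2d\Gamma}
=\Delta_KN_S^5\,(162e^4)^d\,e^{2d\Gamma}\le T .
\]
So two indices $j<j'$ have the same data. Put $t=j'-j$ and $w=w_{j'}/w_j$.

By the first datum, $(w)=\mathfrak a_{j'}\mathfrak a_j^{-1}$, so $w$ is an $S$-unit. The first datum also gives $|\log|w|_v-t\xi_v|\le1$ at each archimedean place. These places contribute at most $1$ to the sum in the lemma.

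By the second datum, $|\ord_vw-t\eta_v|\le(\Nm v)^{-2}$ for finite $v\in S$. So the finite places contribute at most
\[
\frac1d\sum_{v\nmid\infty}\frac{\log\Nm v}{(\Nm v)^2}\le\sum_p\frac{\log p}{p^2}<1 .
\]

Finally let $v\in V$. If $v$ is finite, then $\eta_v=0$, so $\ord_vw_j=\ord_vw_{j'}$. The third datum gives $\ord_v(w-1)\ge m_v$, and hence $|w-1|_v\le e^{-\gamma_v}$. If $v$ is archimedean, the same inequality follows from the first and fourth data.
\end{proof}

\section{Proof of Theorem~\ref{three}}\label{sec:three}

Let $T$ be as in Lemma~\ref{unit}, with $\Gamma=8C_1$. We show that $H\le C_2T^3U$ for a computable constant $C_2$, which proves the theorem. Suppose instead that
\begin{equation}\label{big}
H>C_2T^3U .
\end{equation}
We impose finitely many computable lower bounds on $C_2$ as we go. The implied constants below do not depend on $C_2$.

The vector field $\partial$ has finitely many zeros, so for large $C_2$ the point $P$ is not one of them. Put
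\[
V=\{v\in S:\lambda_{1,v}>\max(\lambda_{0,v},\lambda_{\infty,v})\},\qquad W=S\setminus V .
\]
Lemma~\ref{compare}(a) and the definition of $U$ give
\begin{equation}\label{rest}
\sum_{v\notin V}\mu_v\lambda_{1,v}\ll U,\qquad
\sum_{v\notin W}\mu_v(\lambda_{0,v}+\lambda_{\infty,v})\ll U .
\end{equation}
By Lemma~\ref{compare}(b), both $h_0$ and $h_1$ equal $H+O(H^{2/3})$. So for large $C_2$,
\begin{equation}\label{mass}
H/2\le\sum_{v\in V}\mu_v\lambda_{1,v}\le2H .
\end{equation}

Let $q=\lfloor H/(2C_1)\rfloor$. For large $C_2$ we have $q\ge H/(4C_1)$. Define
\[
\gamma_v=\frac{\lambda_{1,v}}q\quad(v\in V),\qquad
\xi_v=\begin{cases}\Lambda(\lambda_{0,v}-\lambda_{\infty,v})/q&\text{if }v\in W,\\ 0&\text{if }v\notin W.\end{cases}
\]
By \eqref{mass}, $\sum_{v\in V}\mu_v\gamma_v\le8C_1=\Gamma$. By \eqref{rest} and \eqref{big},
\[
\Bigl|\sum_v\mu_v\xi_v\Bigr|\ll\frac{|h_0-H|+U}{H}\ll H^{-1/3}+\frac UH\ll\frac1{C_2^{1/3}\,T}.
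\]
So Lemma~\ref{unit} applies when $C_2$ is large. Let $t$ and $w$ be given by that lemma, and put
\[
n=\Bigl\lfloor\frac q{\Lambda t}\Bigr\rfloor .
\]
We have $q/(\Lambda t)\gg H/T>C_2$. Thus, for large $C_2$,
\[
n\ge B,\qquad n\gg H/T,\qquad \Lambda\le q/n\le2\Lambda T,\qquad
\Bigl|\frac1n-\frac{\Lambda t}q\Bigr|\le\frac1{n^2}.
\]

We now check the hypotheses of Proposition~\ref{gap}. Hypothesis (i) is part of \eqref{mass}, and (ii) holds by the choice of $w$. For (iii), write
\[
\delta_v=\bigl(\log|w|_v-t\xi_v\bigr)
+\Bigl(t\xi_v-\frac{\Lambda t}q(\lambda_{0,v}-\lambda_{\infty,v})\Bigr)
+\Bigl(\frac{\Lambda t}q-\frac1n\Bigr)(\lambda_{0,v}-\lambda_{\infty,v}).
\]
The first term vanishes outside $S$, and the second vanishes on $W$. Lemma~\ref{unit} and \eqref{rest} give
\[
\sum_v\mu_v|\delta_v|\le2+O\Bigl(\frac{TU}H\Bigr)+\frac{h_0+H}{n^2}
\le2+O\Bigl(\frac{TU+T^2}{H}\Bigr).
\]
By \eqref{big}, this is at most $3$ for large $C_2$.

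Proposition~\ref{gap} now yields
\[
H\le C_1q+C_1(q/n)^3\le H/2+C_1(2\Lambda T)^3 .
\]
This contradicts \eqref{big} once $C_2\ge16C_1\Lambda^3$. \qed

\section{Proofs of Theorem~\ref{main} and Corollary~\ref{H10}}

\begin{proof}[Proof of Theorem~\ref{main}]
Constants may now depend on $k$, $X$ and $\varphi$. Minkowski's discriminant bound gives $d\ll\log(2\Delta_K)$, so $e^{O(d)}\le(2\Delta_K)^{O(1)}$.

\emph{Extending the field.}
Let $K'/K$ be an extension of bounded degree $r$ that is unramified at the finite places not dividing a fixed integer $M\ge1$. Let $S'$ be the set of places above $S$. Passing from $(K,S)$ to $(K',S')$ changes neither $h$ nor $h^S$, and $N_{S'}\le N_S^r$. By the Dedekind--Hensel bound, the different of $K'/K$ divides $M\cdot r!$. Hence
\[
\Delta_{K'}\le\Delta_K^r\,(M\cdot r!)^{rd}\le(2\Delta_K)^{O(1)} .
\]
It is therefore enough to prove the inequality of the theorem over such a $K'$. In particular, we may replace $k$ by a fixed finite extension $k'$, and $K$ by $Kk'$.

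\emph{The case of at least three poles.}
After extending $k$, choose three distinct poles $c_0,c_1,c_\infty\in X(k)$ of $\varphi$. The only pole of $z_j$ is a pole of $\varphi$, so $z_j$ is integral over $k[\varphi]$. An equation of integral dependence gives
\[
\lambda_{j,v}\le O(1)\cdot\log^+|\varphi(P)|_v+O_v(1).
\]
Hence $U\ll1+h^S(\varphi(P))$.

Let $\Psi(z_\infty,\varphi)=0$ be the irreducible relation between $z_\infty$ and $\varphi$. Then $\varphi(P)$ is a root of the nonzero polynomial $\Psi(z_\infty(P),Y)$, whose height is $O(1+H)$. So $h(\varphi(P))\ll1+H$. Theorem~\ref{three} now gives the result.

\emph{The case $g\ge1$.}
After extending $k$, choose two independent divisor classes of order $2$, represented by divisors $Z_1,Z_2$. Choose functions $\psi_i$ with divisors $2Z_i$. Such data exist because the $2$-torsion of the Jacobian has order $4^g$. They can be found by enumerating divisors, since Riemann--Roch computations decide whether a divisor is principal.

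Adjoining $\sqrt{\psi_1}$ and $\sqrt{\psi_2}$ to $k(X)$ defines a geometrically connected \'etale cover $\pi:X'\to X$ of degree $4$. The function $\varphi\circ\pi$ has at least four distinct poles. For a computable $M$, the map $\pi$ extends to a finite \'etale morphism of projective models over $\OO_k[1/M]$. So a point $P'$ above $P$ is defined over an extension of $K$ of degree at most $4$ that is unramified at the finite places not dividing $M$. This is the Chevalley--Weil theorem; see \cite[\S10.3]{BG}, and \cite{BSS} for an explicit form. Apply the previous case to $X'$, $\varphi\circ\pi$ and $P'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{H10}]
The cases not covered by Theorem~\ref{main} are classical. We include them for completeness.

By factoring, we may assume that $f$ is nonconstant and irreducible over $\Q$. If $f$ is not absolutely irreducible, its rational zeros lie in the finite intersection of two distinct conjugate components, and can be listed.

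Otherwise, let $X$ be the smooth projective model of the curve $f=0$. The finitely many singular points of the plane curve can be tested directly. Every other rational solution comes from a point of $X(\Q)$. Let $\Sigma\subset X(\Qb)$ be the set of points where $x$ or $y$ has a pole. Choose $a\in\Z$ so that $\varphi=x+ay$ has a pole at every point of $\Sigma$.

If $g\ge1$ or $\#\Sigma\ge3$, Theorem~\ref{main} bounds the integer $\varphi(P)$ at every integral solution, and the solutions can be listed.

Suppose now that $g=0$ and $\#\Sigma\le2$. Then $X$ is isomorphic to a conic. We can decide whether $X(\Q)$ is empty, and parametrize $X$ if it is not. Assume that it is not.

If $\#\Sigma=1$, choose a coordinate $t$ on $X$ with its pole at $\Sigma$. Then $x,y\in\Q[t]$, and $t$ is integral over $\Q[\varphi]$. So integral solutions have $t\in M^{-1}\Z$ for a computable $M$. On this set the condition $x(t),y(t)\in\Z$ is periodic, with a computable period. A finite check shows whether it holds for no $t$ or for infinitely many.

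If $\#\Sigma=2$, let $k$ be the field of definition of the two points. It is $\Q$ or a quadratic field. Choose $t\in k(X)$ whose divisor is the difference of the two points, normalized to equal $1$ at some rational point. Then $x,y\in k[t,t^{-1}]$. If $k\ne\Q$, a point of $X(k)\setminus\Sigma$ is rational exactly when the value of $t$ there has norm $1$.

Both $t$ and $t^{-1}$ are integral over $k[\varphi]$. So for a computable $M$, both $Mt$ and $Mt^{-1}$ take values in $\OO_k$ at integral solutions. This confines $t$ to finitely many computable cosets $\alpha\OO_k^\times$. Write $t=\alpha\epsilon$. The condition $x,y\in\OO_k$ depends only on the unit $\epsilon$ modulo a computable integer. The norm condition depends only on the norm of $\epsilon$. Hence the admissible values of $t$ form a computable finite union of cosets of a subgroup of finite index in $\OO_k^\times$. We can decide whether this union is empty or infinite, and list it when it is finite.
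\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Al} L. Alp\"oge, \emph{Modularity and effective Mordell I}, preprint, 2021.

\bibitem{AL} L. Alp\"oge and B. Lawrence, \emph{Conditional algorithmic Mordell}, preprint, 2024.

\bibitem{Ba1} A. Baker, \emph{Contributions to the theory of Diophantine equations I}, Philos. Trans. Roy. Soc. London Ser. A 263 (1968), 173--191.

\bibitem{Ba2} A. Baker, \emph{Bounds for the solutions of the hyperelliptic equation}, Proc. Cambridge Philos. Soc. 65 (1969), 439--444.

\bibitem{BC} A. Baker and J. Coates, \emph{Integer points on curves of genus 1}, Proc. Cambridge Philos. Soc. 67 (1970), 595--602.

\bibitem{Bi} Yu. Bilu, \emph{Effective analysis of integral points on algebraic curves}, Israel J. Math. 90 (1995), 235--252.

\bibitem{BB} Yu. Bilu and Y. Bugeaud, \emph{D\'emonstration du th\'eor\`eme de Baker--Feldman via les formes lin\'eaires en deux logarithmes}, J. Th\'eor. Nombres Bordeaux 12 (2000), 13--23.

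\bibitem{BSS} Yu. Bilu, M. Strambi and A. Surroca, \emph{Quantitative Chevalley--Weil theorem for curves}, Monatsh. Math. 171 (2013), 1--32.

\bibitem{Bo82} E. Bombieri, \emph{On the Thue--Siegel--Dyson theorem}, Acta Math. 148 (1982), 255--296.

\bibitem{Bo83} E. Bombieri, \emph{On Weil's ``th\'eor\`eme de d\'ecomposition''}, Amer. J. Math. 105 (1983), 295--308.

\bibitem{Bo93} E. Bombieri, \emph{Effective Diophantine approximation on $\mathbf G_m$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 20 (1993), 61--89.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{BV} E. Bombieri and J. Vaaler, \emph{On Siegel's lemma}, Invent. Math. 73 (1983), 11--32.

\bibitem{BS} V. Bosser and A. Surroca, \emph{Upper bound for the height of $S$-integral points on elliptic curves}, arXiv preprint, August 2012.

\bibitem{CLZ} P. Corvaja, D. Lombardo and U. Zannier, \emph{Examples of effectivity for integral points on certain curves of genus 2}, preprint, 2024.

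\bibitem{Dy} F. J. Dyson, \emph{The approximation to algebraic numbers by rationals}, Acta Math. 79 (1947), 225--240.

\bibitem{Fe} N. I. Feldman, \emph{An effective refinement of the exponent in Liouville's theorem}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971), 973--990.

\bibitem{He} F. Hess, \emph{Computing Riemann--Roch spaces in algebraic function fields and related topics}, J. Symbolic Comput. 33 (2002), 425--445.

\bibitem{La} S. Lang, \emph{Integral points on curves}, Publ. Math. IH\'ES 6 (1960), 27--43.

\bibitem{Pa1} H. Pasten, \emph{Power-saving bounds for Thue--Mahler and Mordell equations}, arXiv:2608.23559.

\bibitem{Pa2} H. Pasten, \emph{A bound related to the $abc$ conjecture}, arXiv:2612.02284.

\bibitem{Si} C. L. Siegel, \emph{\"Uber einige Anwendungen diophantischer Approximationen}, Abh. Preuss. Akad. Wiss. Phys.-Math. Kl. (1929), Nr.~1.

\bibitem{Vi} C. Viola, \emph{On Dyson's lemma}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 12 (1985), 105--135.

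\bibitem{Vo} P. Vojta, \emph{Dyson's lemma for products of two curves of arbitrary genus}, Invent. Math. 98 (1989), 107--113.

\end{thebibliography}

\end{document}
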